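\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\mf}{\mathfrak}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\grade}{grade}
\DeclareMathOperator{\pdim}{pdim}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title{The linkage class of a complete intersection of arbitrary grade}
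\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the licci ideals of every grade $c\ge2$ up to specialization, in arbitrary Noetherian local rings and in every characteristic. The classes are indexed by double cosets in the Weyl group of a T-shaped diagram. This was conjectured by Guerrieri, Ni and Weyman, who proved the case $c=3$ in characteristic zero. Each class has a generic member defined over $\mb Z$. Using lattice vertex operators, we give one formula for the minimal free resolutions of all these generic members, and we express the Betti numbers of any licci ideal as a count of lattice points. As an application we answer a question of Huneke on equigenerated Gorenstein licci ideals.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Two proper ideals $I,J$ of grade $c$ in a Noetherian local ring $R$ are \emph{linked} if $I=K:J$ and $J=K:I$ for some ideal $K$ generated by a regular sequence of length $c$. An ideal is \emph{licci} if a finite chain of links joins it to a complete intersection. Licci ideals are \emph{perfect}, that is, $\pdim R/I=\grade I$. For $c=2$ the converse holds, and the Hilbert--Burch theorem lists the generic examples together with their resolutions.

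To formulate the analogous problem for larger $c$, call $IS$ a \emph{specialization} of the perfect ideal $I$ if $R\to S$ is a local homomorphism of Noetherian local rings and $\grade IS=\grade I$. Write $J_1\approx J_2$ if both are specializations of one perfect ideal. For power series rings over a field, work of Buchweitz \cite{Buc} and Herzog \cite{Her} divides the licci ideals into \emph{Herzog classes}, each with a generic member. That theory does not say what the classes are.

For Gorenstein ideals of grade three they were found by Buchsbaum and Eisenbud \cite{BE77}. Guerrieri, Ni and Weyman \cite{GNW1} then treated all grade three licci ideals in rings containing a field of characteristic zero. They indexed the classes by double cosets in a Kac--Moody Weyl group, took the generic members from Schubert varieties, and wrote down their resolutions. For general $c$, Ni \cite[Theorem 2.28]{Ni} showed that a licci ideal is a specialization of one of the analogous examples when its grade, deviation and type correspond to a Dynkin diagram; uniqueness of the example was left open. In \cite{GNW2} the double cosets are encoded as pairs of partitions $(\lambda,\mu)$, and it is conjectured that they index the Herzog classes for every $c$. The obstacle is that \cite{GNW1} rests on the generic ring for resolutions of length three, for which no counterpart is available in greater length.

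In this paper we prove the conjecture, with no restriction on the grade or on the local ring. To each nontrivial double coset $\sigma$ we attach an ideal $I_\sigma$ in a polynomial ring over $\mb Z$ and an explicit free resolution $\mb F^\sigma$ (Theorem~\ref{thm:res}). Every licci ideal is a specialization of exactly one $I_\sigma$, and $\mb F^\sigma$ specializes to its minimal free resolution (Theorem~\ref{thm:main}). Theorem~\ref{thm:classes} identifies the Herzog classes and the links between them. Corollary~\ref{cor:betti} computes all Betti numbers from $(\lambda,\mu)$. Corollary~\ref{cor:huneke} shows that a Gorenstein licci ideal generated by forms of one degree $\delta$ has at most $(c-1)\delta+1$ minimal generators.

We will need the following classical result on links.

\begin{thm}[\cite{PS}, \cite{Gol}]\label{thm:PSG}
Let $I$ be a perfect ideal of grade $c$ in a Noetherian ring $R$, and let $\mb F$ be a free resolution of $R/I$ of length $c$. Let $K\subseteq I$ be generated by a regular sequence of length $c$, and let $\psi$ be a map from its Koszul complex to $\mb F$ lifting $R/K\to R/I$. Then $J=K:I$ is generated by $K$ and the entries of $\psi_c$. It is perfect of grade $c$ or the unit ideal, $K:J=I$, and $J/K\cong\Ext^c_R(R/I,R)$.
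\end{thm}

We also use this form of the acyclicity criterion \cite{BE73}: a complex of finite free modules of length at most $c$ is acyclic if it is exact at all primes not containing some ideal of grade at least $c$. Together they show that links commute with base change:
\begin{equation}\label{eq:basechange}
(K:I)S=KS:IS\quad\text{if $S$ is a Noetherian $R$-algebra, $IS\ne S$ and $\grade KS\ge c$.}
\end{equation}

Two ideas take the place of the generic ring. The first is to change the linking sequence one element at a time. If $K=\mf b+(a)$ and $K'=\mf b+(a')$ share their first $c-1$ generators, then
\begin{equation}\label{eq:onestep}
a\,(K':I)\equiv a'\,(K:I)\pmod{\mf b},
\end{equation}
since both sides equal $aa'\bar I^{-1}$ in the total quotient ring of $R/\mf b$. So the new link is determined by the old one, with no auxiliary data. This lets us compare two presentations of one ideal along a reduced word. The argument is modelled on generic linkage \cite{HU87} and on the way galleries determine the codistance in a twin building \cite{Tits}.

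The second idea is to enlarge the Koszul complex. Contraction by a unimodular vector makes an exterior algebra into an exact complex. We embed the exterior algebra in a representation $M$ of the whole Kac--Moody algebra, on which each point of a Schubert cell acts as an exact differential. A truncation of $M$ then gives the resolution.

The lattice, representation and cells are introduced in \S\ref{sec:bg}, and the resolutions are built in \S\ref{sec:res}. We study links on the cells in \S\ref{sec:link} and prove the classification in \S\ref{sec:class}. In \S\ref{sec:concl} we compare with earlier results and say what remains open. Throughout, $c\ge2$ is fixed, local rings are Noetherian, and the unit ideal has infinite grade.

\section{Representation theory background}\label{sec:bg}

\subsection{The lattice and the Weyl group}
Following \cite{GNW1,GNW2}, let $T$ be the diagram with two infinite arms
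\[
\begin{array}{ccccccccccc}
x_1&-&\cdots&-&x_{c-1}&-&y_1&-&y_2&-&\cdots\\
&&&&|\\
&&&&z_1&-&z_2&-&\cdots
\end{array}
\]
(our numbering of the $x$-arm starts at its end). Let $\Lambda$ be the free abelian group on
\[
\mc E=\{\eps_1,\dots,\eps_c\}\cup\{\eta_1,\eta_2,\dots\}\cup\{\zeta_1,\zeta_2,\dots\}.
\]
We give $\Lambda$ the symmetric form in which each basis vector has square $1$, $(\eta_i,\zeta_j)=-1$, and all other pairs of basis vectors are orthogonal. Order $\mc E$ by $\eps_1>\dots>\eps_c$, $\eps_c>\eta_1>\eta_2>\cdots$ and $\eps_c>\zeta_1>\zeta_2>\cdots$. The simple roots are the differences of consecutive elements:
\[
\alpha_{x_i}=\eps_i-\eps_{i+1},\qquad \alpha_{y_j}=\eta_{j-1}-\eta_j,\qquad \alpha_{z_j}=\zeta_{j-1}-\zeta_j\qquad(\eta_0=\zeta_0=\eps_c).
\]
Their Gram matrix is the Cartan matrix of $T$, and $\eps_1$ is the fundamental weight of $x_1$. The Weyl group $W$ acts by $s_j\phi=\phi-(\phi,\alpha_j)\alpha_j$. We write $W_j$ for the subgroup generated by the $s_i$ with $i\ne j$, and $\chi$ for the symmetry that exchanges the $y$-arm with the $z$-arm and $\eta_j$ with $\zeta_j$.

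For $\phi\in\Lambda$, let $\lev\phi$ be the sum of all its coefficients. Let $m_y(\phi)$ and $m_z(\phi)$ be the sums of the coefficients of the $\eta_j$ and of the $\zeta_j$. Put $\mc E_0=\{\eps_i\}\cup\{\eta_j\}$ and $\kappa=\eps_1+\dots+\eps_c$, and let $\eps_\Gamma$ be the sum of the elements of a finite set $\Gamma\subset\mc E_0$. Define
\[
\lambda_\theta(\phi)=(\theta,\phi)+m_z(\phi)\quad(\theta\in\mc E_0),\qquad \mu_j(\phi)=\text{the coefficient of $\zeta_j$ in $\phi$}.
\]
Then $\phi\mapsto(\lambda,\mu)$ identifies $\Lambda$ with the pairs of finitely supported integer sequences, and $W_{z_1}$ acts by permuting the entries of each sequence. Write $|\cdot|$ for the sum of the entries and $\|\cdot\|^2$ for the sum of their squares. With $m=m_z(\phi)$ and $i=\lev\phi$,
\begin{equation}\label{eq:coords}
|\mu|=m,\qquad |\lambda|=(c-1)m+i,\qquad (\phi,\phi)=\|\lambda\|^2+\|\mu\|^2-(c-2)m^2-2mi .
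\end{equation}

Let $\tau\in W\eps_1$, and let $\ell(\tau)$ be the least length of an element $w$ with $w\eps_1=\tau$. We have $\ell(s_j\tau)<\ell(\tau)$ exactly when $(\tau,\alpha_j)<0$, and such a $j$ exists unless $\tau=\eps_1$. Since $\eps_1-\tau$ is a nonnegative combination of simple roots, the last nonzero coefficient of $\tau$ on either infinite arm is positive. Applying $W_{z_1}$, we see that $\lambda(\tau)$ and $\mu(\tau)$ have no negative entries.

Let ${}^{z_1}W^{x_1}$ be the set of minimal representatives for $W_{z_1}\backslash W/W_{x_1}$. The map $\sigma\mapsto\tau=\sigma\eps_1$ identifies it with the set of $\tau$ satisfying $(\tau,\alpha_j)\ge0$ for all $j\ne z_1$. For such $\tau$, the sequences $\lambda(\tau),\mu(\tau)$ are the partitions of \cite{GNW2}.

\subsection{The representation $V$}
Let $\mf g$ be the Lie algebra over $\mb Q$ with generators $e_j,f_j,h_j$ $(j\in T)$ and the Chevalley--Serre relations. Let $V_{\mb Q}$ be the module generated by a vector $v$ subject to
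\begin{equation}\label{eq:V}
e_jv=0,\qquad h_jv=(\eps_1,\alpha_j)v,\qquad f_j^{1+(\eps_1,\alpha_j)}v=0 .
\end{equation}
It is the irreducible integrable module of highest weight $\eps_1$ \cite[Corollary 10.4]{Kac}, and it is graded by $\Lambda$. All such statements about $T$ follow by taking a union over finite subdiagrams.

Let $V$ be the lattice generated from $v$ by the divided powers of the $f_j$. It is the sum of its weight spaces, which are free of finite rank, and it is stable under the divided powers of the $e_j$. So for any ring $R$ and $r\in R$, the operators $u_j(r)=\exp(re_j)$ and $u^-_j(r)=\exp(rf_j)$ act on $V\otimes R$. A \emph{point} over $R$ is a vector obtained from $v$ by applying finitely many of them.

If a finite set $\Theta\subset T$ is a disjoint union of chains, the operators with $j\in\Theta$ come from an action of the corresponding product $L_\Theta$ of groups $\SL_n(R)$; see \cite[II.1.20]{Jan}. Let $B_\Theta\subset L_\Theta$ be the lower triangular subgroup. In $L_j=\SL_2(R)$ put
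\[
n_j(r)=\begin{pmatrix}r&-1\\1&0\end{pmatrix}=u_j(r)\,n_j(0),\qquad n_j(0)=u_j(-1)u_j^-(1)u_j(-1).
\]

The weights of $V$ have $m_z\ge0$. Those with $m_z=0$ are the elements of $\mc E_0$. Their weight spaces form the standard representation of the chain $x_1,\dots,x_{c-1},y_1,y_2,\dots$, on which the nodes $z_2,z_3,\dots$ act trivially. The same holds with the arms exchanged. Choose bases by $v_{\eps_1}=v$ and $v_{\theta'}=f_jv_\theta$ for $\alpha_j=\theta-\theta'$. A vector $p\in V\otimes R$ then has coordinates $p_\theta$ for $\theta\in\mc E$.

\begin{definition}
A \emph{family} over $R$ is a finitely supported tuple $a=(a_\theta)_{\theta\in\mc E}$ in $R$. We put
\[
K(a)=(a_{\eps_1},\dots,a_{\eps_c}),\qquad I(a)=K(a)+(a_{\eta_1},a_{\eta_2},\dots),\qquad J(a)=K(a)+(a_{\zeta_1},a_{\zeta_2},\dots).
\]
The \emph{flag} of $a$ is the collection of ideals $\mf a_\theta(a)=(a_{\theta'}:\theta'\ge\theta)$. The family is \emph{regular} if each $a_{\eps_i}$ is a nonzerodivisor on $R/(a_{\eps_1},\dots,a_{\eps_{i-1}})$, where the zero ring is allowed.
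\end{definition}

The three ideals and regularity depend only on the flag. We apply these notions to vectors through their coordinates. Elements of $B_\Theta$ do not change flags, because the only weights of $V$ above an element of $\mc E$ lie in $\mc E$. Also $J(p)=I(\chi p)$.

\begin{lem}\label{lem:step}
Let $p$ be a point, $\alpha_j=\theta-\theta'$, and $p'=n_j(r)p$. Then $p'_\theta=rp_\theta-p_{\theta'}$ and $p'_{\theta'}=p_\theta$. The other coordinates are unchanged, with two exceptions. If $j=y_1$, the $\zeta$-coordinates satisfy
\begin{equation}\label{eq:quadric}
p_{\eps_c}\,p'_{\zeta_m}\equiv p'_{\eps_c}\,p_{\zeta_m}\pmod{p_{\eps_1},\dots,p_{\eps_{c-1}}}.
\end{equation}
If $j=z_1$, the $\eta$-coordinates satisfy the symmetric congruence.
\end{lem}

\begin{proof}
Only \eqref{eq:quadric} needs proof. Signed permutations of the $\zeta$-coordinates commute with $L_{y_1}$, so we may take $m=1$. The nodes $x_1,\dots,x_{c-1},y_1,z_1$ form a diagram of type $D_{c+1}$. They generate from $v$ its vector representation $V'$, a sum of weight spaces of $V$ with weights $\eps_i$, $\eta_1$, $\zeta_1$ and $\eta_1+\zeta_1-\eps_i$. Let $p^*$ be the coordinate on $f_{y_1}v_{\zeta_1}$, so that $p'_{\zeta_1}=rp_{\zeta_1}-p^*$. The invariant quadratic form on $V'$ is
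\[
Q(p)=p_{\eps_c}p^*-p_{\eta_1}p_{\zeta_1}+\sum_{i<c}\pm p_{\eps_i}\,p_{\eta_1+\zeta_1-\eps_i}.
\]
Here the first two terms are dictated by $L_{y_1}$-invariance, and the other coefficients by invariance under the $n_i(0)$.

Over a $\mb Q$-algebra, $p\otimes p$ lies in the submodule generated by $v\otimes v$. The projection of this submodule to $V'\otimes V'$ is generated by $v\otimes v$ under $\mf{so}_{2c+2}$, so the invariant form kills it. Thus $Q(p)=0$. This is a polynomial identity with integer coefficients in the parameters of $p$, so it holds over every ring. It gives \eqref{eq:quadric}.
\end{proof}

\begin{lem}\label{lem:reg}
Let $a$ be a regular family over $R$ and $\alpha_j=\theta-\theta'$. Replacing $(a_\theta,a_{\theta'})$ by $(Xa_\theta-a_{\theta'},a_\theta)$ gives a regular family over $R[X]$.
\end{lem}

\begin{proof}
We may assume $\theta=\eps_i$ and work modulo $a_{\eps_1},\dots,a_{\eps_{i-1}}$. The polynomial $b=Xa_\theta-a_{\theta'}$ is a nonzerodivisor because its leading coefficient is. Suppose $i<c$ and $ga_\theta=g'b$. Then $g'a_{\theta'}\in(a_\theta)$, so $g'\in(a_\theta)$ and $g\in(b)$. Finally $(b,a_\theta)=(a_\theta,a_{\theta'})$.
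\end{proof}

\subsection{Schubert cells}
For each $w\in W$ fix a reduced word $s_{j_1}\cdots s_{j_\ell}$, and put
\[
A_w=\mb Z[X_1,\dots,X_\ell],\qquad g_w=n_{j_1}(X_1)\cdots n_{j_\ell}(X_\ell),\qquad p^w=g_wv .
\]
Write $K_w,I_w,J_w$ for the three ideals of $p^w$. For $\sigma\in{}^{z_1}W^{x_1}$, the point $p^\sigma$ is the usual parametrization of the Schubert cell, and $I_\sigma$ is an integral form of the example in \cite{GNW1,GNW2,Ni}. By Lemmas \ref{lem:step} and \ref{lem:reg}, $p^w$ is regular over $\Bbbk[X_1,\dots,X_\ell]$ for every ring $\Bbbk$.

Let $\dot w$ be the value of $g_w$ at $X=0$, and put $U=g_w\dot w^{-1}$. Then $U$ is a product of exponentials of root vectors with coefficients $X_i$, for the positive roots
\[
\beta_i=s_{j_1}\cdots s_{j_{i-1}}\alpha_{j_i}.
\]
So $p^w=U\dot wv$ is a generator of the weight space of $\tau=w\eps_1$, plus terms of higher weight with coefficients in $(X_1,\dots,X_\ell)$. Hence $I_w=(1)$ if $m_z(\tau)=0$, and $I_w\subseteq(X_1,\dots,X_\ell)$ otherwise.

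Now let $(R,\mf m)$ be local. Let $C_\tau=C_\tau(R)$ be the set of images of $p^w$ under the homomorphisms $A_w\to R$ that send all variables into $\mf m$.

\begin{lem}\label{lem:cells}
The set $C_\tau$ depends only on $\tau$, and the following hold.
\begin{enumerate}
\item If $(\tau,\alpha_j)\ge0$, then $n_j(\mf m)C_\tau=C_{s_j\tau}$ and $u_j(R)C_\tau=C_\tau$.
\item If $r\in\mf m$, or if $r\in R$ and $(\tau,\alpha_j)<0$, then $n_j(r)C_\tau\subseteq B_jC_{s_j\tau}$.
\item If $\Theta$ is a finite disjoint union of chains, then $L_\Theta C_\tau\subseteq\bigcup_{\tau'}B_\Theta C_{\tau'}$, where $\tau'$ runs over the orbit of $\tau$ under $\langle s_j:j\in\Theta\rangle$.
\end{enumerate}
\end{lem}

\begin{proof}
For distinct nonadjacent nodes, $L_i$ and $L_j$ commute. For adjacent nodes, multiplication in $\SL_3$ gives
\begin{align}
n_i(r_1)n_j(r_2)n_i(r_3)&=n_j(r_3)n_i(r_1r_3-r_2)n_j(r_1),\label{eq:braid}\\
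u_j(r)n_i(r_1)n_j(r_2)&=n_i(r_1)n_j(r_2+r_1r)u_i(r).\label{eq:push}
\end{align}
Moreover $n_i(r_1)^{-1}u_j(r)n_i(r_1)$ is upper unitriangular. By \eqref{eq:braid}, the set $N_w=n_{j_1}(\mf m)\cdots n_{j_\ell}(\mf m)$ does not depend on the reduced word. Since $L_j$ fixes $v$ for $j\ne x_1$, the set $C_\tau=N_wv$ depends only on $wW_{x_1}$.

(1) Take $w$ of minimal length, so that $s_jw>w$. The first equality is then clear. Let $\mc U$ be the group generated by all the $u_i(R)$; it fixes $v$. We show by induction on length that $s_jw>w$ implies $u_j(R)N_w\subseteq N_w\mc U$. If $w\neq e$, choose $i$ with $s_iw<w$. Write $w=w_1w_2$, where $w_1\in\langle s_i,s_j\rangle$ and $w_2$ is minimal in $\langle s_i,s_j\rangle w$. Either $w_1=s_i$, or $i,j$ are adjacent and $w_1=s_is_j$. The identities above give $u_j(R)N_{w_1}\subseteq N_{w_1}\langle u_i(R),u_j(R)\rangle$. The inductive hypothesis applies to $w_2$ for both $i$ and $j$.

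(2) A matrix in $L_j$ lies in $B_ju_j(R)$ if its upper left entry is a unit, and in $B_jn_j(\mf m)$ otherwise. If $(\tau,\alpha_j)<0$, then $C_\tau=n_j(\mf m)C_{s_j\tau}$. For $r'\in\mf m$ the upper left entry $rr'-1$ of $n_j(r)n_j(r')$ is a unit, so (1) gives the claim. The remaining case is part of (1).

(3) The same decomposition of $L_j$ gives $L_jC_\tau\subseteq B_j(C_\tau\cup C_{s_j\tau})$. The groups $L_j$ with $j\in\Theta$ generate $L_\Theta$, and $L_jB_\Theta\subseteq B_\Theta L_j$. So the union in (3) is stable under $L_\Theta$.
\end{proof}

\section{A family of resolutions of length $c$}\label{sec:res}

\subsection{The indexing set}
Define $q(\phi)=(\phi,\phi)-\lev\phi+2m_z(\phi)$. This function is $W_{z_1}$-invariant. For $\phi=\sum b_i\eps_i+\sum\nu_j\eta_j+\sum\mu_j\zeta_j$ we have
\begin{equation}\label{eq:q}
q(\phi)=\sum b_i(b_i-1)+\sum\nu_j(\nu_j-1)+\sum\mu_j(\mu_j+1)-2m_y(\phi)m_z(\phi).
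\end{equation}
So $q$ takes even values, and $q(\chi(\kappa-\phi))=q(\phi)$. Call $\phi$ \emph{Koszul} if it is a sum of distinct $\eps_i$, possibly empty.

Suppose $q(\phi)\le0$. Then $m_ym_z\ge0$, and if $m_ym_z=0$ then all $b_i,\nu_j,-\mu_j$ lie in $\{0,1\}$. Therefore:
\begin{enumerate}
\item[(a)] if $m_z(\phi)=0$, then $\phi=\eps_\Gamma$ for some $\Gamma\subset\mc E_0$;
\item[(b)] if $m_z(\phi)<0$, then $m_y(\phi)\le0$;
\item[(c)] if $m_z(\phi)\ge0$ and $\phi$ is not Koszul, then $m_y(\phi)>0$.
\end{enumerate}
For $\tau\in W\eps_1$ with $k=m_z(\tau)$, set
\[
\mc B(\tau)=\{\phi\in\Lambda:\ q(\phi)\le0,\ \ q(\phi-\tau)\le0,\ \ 0\le m_z(\phi)<k\}.
\]

\begin{lem}\label{lem:B}
The set $\mc B(\tau)$ is finite. Each $\phi\in\mc B(\tau)$ satisfies $q(\phi)\,q(\phi-\tau)=0$ and $0\le\lev\phi\le c$. If its level is $0$, then $\phi=0$. If its level is $1$, then $\phi\in\mc E_0$. If its level is $c$, then $\phi=\kappa+\tau-\zeta_j$ for some $j$.
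\end{lem}

\begin{proof}
We induct on $\ell(\tau)$, starting from $\mc B(\eps_1)=\emptyset$. The assertions are invariant under $W_{z_1}$, which preserves the sets $\mc E_0$ and $\{\kappa-\zeta_j\}$. This settles the case where $(\tau,\alpha_j)<0$ for some $j\ne z_1$. Otherwise $(\tau,\alpha_{z_1})<0$, and the case just settled applies to $\chi\tau$.

Let $\phi\in\mc B(\tau)$ be non-Koszul, and put $\phi'=\chi(\kappa+\tau-\phi)$. Then $q(\phi')=q(\phi-\tau)$ and $q(\phi'-\chi\tau)=q(\phi)$. By (b) and (c),
\[
m_z(\phi')=-m_y(\phi-\tau)\ge0,\qquad m_z(\phi'-\chi\tau)=-m_y(\phi)<0 .
\]
Also $m_y(\phi')=k-m_z(\phi)>0$. So $\phi'$ is a non-Koszul element of $\mc B(\chi\tau)$, of level $c+1-\lev\phi$. The assertions for $\phi'$ give those for $\phi$.

There are finitely many Koszul elements, and they have $q=0$. Only $\phi=\kappa$ needs comment. If $\kappa\in\mc B(\tau)$, then $2m_y(\tau)=q(\chi\tau)=q(\kappa-\tau)\le0$ and $k>0$. Hence $\tau=\zeta_j$ for some $j$, as required.
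\end{proof}

\subsection{Vertex operators}
We use the operators of Frenkel and Kac \cite{FK}, in the integral form of Borcherds \cite{Bor}. The exact differential $D$ below is the zero mode familiar from the $\eta\xi$ system of \cite{FMS}. Points of a highest weight orbit also appear as square-zero odd elements in \cite{CP}. We include the computations we need.

Let $\mc S$ be the polynomial ring over $\mb Z$ in variables $c_{\theta,n}$ of degree $n$, for $\theta\in\mc E$ and $n\ge1$. Put $E_\theta(\xi)=1+\sum_n c_{\theta,n}\xi^n$, and extend to all $\theta\in\Lambda$ by $E_{\theta+\theta'}=E_\theta E_{\theta'}$. Define ring homomorphisms $E^*_\theta(\xi)\colon\mc S\to\mc S[\xi^{-1}]$ by
\[
E^*_\theta(\xi)\,E_{\theta'}(\xi')=(1-\xi'/\xi)^{(\theta,\theta')}E_{\theta'}(\xi').
\]
Fix a total order on $\mc E$. For $\theta,\theta'\in\mc E$, let $\sgn(\theta,\theta')=-1$ if they are orthogonal and $\theta$ comes later, and let it be $1$ otherwise. Extend bimultiplicatively. Then
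\[
\sgn(\theta,\theta')\sgn(\theta',\theta)=(-1)^{(\theta,\theta')+\lev\theta\lev\theta'}.
\]
On $\bigoplus_{\phi\in\Lambda}\mc S\cdot[\phi]$ define
\[
Y_\theta(\xi)\big(b\,[\phi]\big)=\sgn(\theta,\phi)\,\xi^{-(\theta,\phi)}E_\theta(\xi)\big(E^*_\theta(\xi)b\big)\,[\phi-\theta],\qquad Y_\theta=\Res_\xi\,\xi^{-m_z(\theta)}Y_\theta(\xi).
\]

Moving $E^*$ past $E$ gives
\begin{equation}\label{eq:ope}
Y_\theta(\xi)Y_{\theta'}(\xi')=\sgn(\theta,\theta')\,(\xi-\xi')^{(\theta,\theta')}N(\xi,\xi'),
\end{equation}
expanded in nonnegative powers of $\xi'$, where
\[
N(\xi,\xi')\big(b\,[\phi]\big)=\sgn(\theta+\theta',\phi)\,\xi^{-(\theta,\phi)}\xi'^{-(\theta',\phi)}E_\theta(\xi)E_{\theta'}(\xi')\big(E^*_\theta(\xi)E^*_{\theta'}(\xi')b\big)\,[\phi-\theta-\theta'].
\]
The operator $N$ is symmetric in $(\theta,\xi)$ and $(\theta',\xi')$, and $N(\xi,\xi)=Y_{\theta+\theta'}(\xi)$. Take the level as parity. The supercommutator of $Y_\theta(\xi)$ and $Y_{\theta'}(\xi')$ is then the difference of the two expansions of the right side of \eqref{eq:ope}, so it is computed by a residue at $\xi=\xi'$. We obtain
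\begin{equation}\label{eq:comm}
[Y_\theta,Y_{\theta'}]=
\begin{cases}
0&\text{if }(\theta,\theta')\ge0,\\
\sgn(\theta,\theta')\,Y_{\theta+\theta'}&\text{if }(\theta,\theta')=-1,\\
-\sgn(\theta,\theta)\big((\theta,\phi)+m_z(\theta)\big)\text{ on }\mc S\cdot[\phi]&\text{if $\theta=-\theta'$ is a simple root.}
\end{cases}
\end{equation}

Now set
\[
M_\phi=\mc S_{-q(\phi)/2}\cdot[\phi],\qquad M=\bigoplus_\phi M_\phi,\qquad M^m=\bigoplus_{m_z(\phi)=m}M_\phi .
\]
Thus $M_\phi=0$ if $q(\phi)>0$, and $M_\phi\cong\mb Z$ if $q(\phi)=0$. The operator $Y_\theta$ raises the $\mc S$-degree on $\mc S\cdot[\phi]$ by $(\theta,\phi)+m_z(\theta)-1$. So it maps $M_\phi$ to $M_{\phi-\theta}$ whenever $(\theta,\theta)+\lev\theta=2$. This holds for $\theta=\pm\alpha_j$ and for $\theta\in\mc E$.

\begin{prop}\label{prop:M}
The operators $e_j=Y_{\alpha_j}$ and $f_j=\sgn(\alpha_j,\alpha_j)Y_{-\alpha_j}$ make $M\otimes\mb Q$ an integrable $\mf g$-module, and their divided powers preserve $M$. There is a linear map $V\to\End M$, $p\mapsto D_p$, with the following properties after any extension of scalars.
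\begin{enumerate}
\item $D_{gp}=gD_pg^{-1}$ for $g=u_j(r)$ and $g=u_j^-(r)$.
\item If $p$ has weight $\theta$, then $D_pM_\phi\subseteq M_{\phi-\theta}$.
\item $D_v^2=0$, and $D_vH+HD_v=1$ for an operator $H$ with $HM_\phi\subseteq M_{\phi+\eps_1}$.
\item If all weights of $p$ lie in $\mc E_0$, then $(M^0,D_p)$ is the Koszul complex on the elements $\pm p_\theta$, with basis $[\eps_\Gamma]$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{eq:comm}, $h_j=[e_j,f_j]$ acts on $M_\phi$ by $-(\alpha_j,\phi)-m_z(\alpha_j)$, and the Chevalley--Serre relations hold. Since $q(\phi\pm n\alpha_j)\to\infty$, the operators $e_j,f_j$ are locally nilpotent.

Let $\alpha=\pm\alpha_j$. Iterating \eqref{eq:ope} writes $Y_\alpha^n$ as the residue of $\Delta^2N$, where $\Delta=\prod_{a<b}(\xi_a-\xi_b)$ and $N$ is symmetric in $\xi_1,\dots,\xi_n$ with integral coefficients. Expand one factor $\Delta$ into its $n!$ terms. They all contribute equally, since $\Delta N$ is antisymmetric. So $Y_\alpha^n/n!$ preserves $M$.

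Put $D=Y_{\eps_1}$. By \eqref{eq:comm}, $D$ satisfies the relations \eqref{eq:V} for the commutator action of $\mf g$. So $v\mapsto D$ extends to a $\mf g$-linear map $V_{\mb Q}\to\End(M\otimes\mb Q)$. It sends $V$ into $\End M$ because the divided powers preserve $M$. This gives (1) and (2).

For (3), $D^2=0$ by \eqref{eq:comm}. Let $H=\Res_\xi\xi^{-1}Y_{-\eps_1}(\xi)$. A degree count as above shows $HM_\phi\subseteq M_{\phi+\eps_1}$, and \eqref{eq:ope} gives $DH+HD=\Res_\xi\xi^{-1}=1$.

For (4), \eqref{eq:comm} gives $D_{v_\theta}=\pm Y_\theta$ for $\theta\in\mc E_0$. By (a), the $[\eps_\Gamma]$ form a basis of $M^0$. Finally $Y_\theta[\eps_\Gamma]$ equals $\sgn(\theta,\eps_\Gamma)[\eps_\Gamma-\theta]$ if $\theta\in\Gamma$, and $0$ otherwise.
\end{proof}

\subsection{Construction of the resolutions}
Fix $w\in W$ with $\tau=w\eps_1$ and $k=m_z(\tau)>0$, and write $A=A_w$. Let $P$ be the projection of $M$ onto $M^{\ge0}$ along $M^{<0}$. Let
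\[
D_0=D_{\dot wv}=\dot wD_v\dot w^{-1}.
\]
Each $n_j(0)$ permutes the $M_\phi$ by an affine map with linear part $s_j$. Hence $D_0$ maps $M_\phi$ to $M_{\phi-\tau}$, and it has the contracting homotopy $H_0=\dot wH\dot w^{-1}$, which maps $M_\phi$ to $M_{\phi+\tau}$.

The operator $U=g_w\dot w^{-1}$ acts on $M\otimes A$. Its $i$th factor is a sum of terms $X_i^n$ times a map $M_\phi\to M_{\phi-n\beta_i}$. Since $m_z(\beta_i)\le0$, both $U$ and $U^{-1}$ preserve $M^{\ge0}\otimes A$.

For $0\le m_z(\phi)<k$, put $F_\phi=D_0M_\phi\subseteq M^{<0}$, and place it in homological degree $\lev\phi$. With $F=\bigoplus F_\phi$, define
\begin{equation}\label{eq:F}
\mb F^w=(F\otimes A,\ \partial),\qquad \partial=(1-P)\,D_0\,U^{-1}PU .
\end{equation}

\begin{thm}\label{thm:res}
The group $F_\phi$ is free of rank one if $\phi\in\mc B(\tau)$, and zero otherwise. Formula \eqref{eq:F} defines a complex of finite free $A$-modules in degrees $0,\dots,c$, whose entries lie in $(X_1,\dots,X_\ell)$. It is homogeneous for $\deg X_i=\beta_i$ and $\deg F_\phi=\phi-(\lev\phi)\tau$.

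If $R$ is a Noetherian $A$-algebra with $\grade I_wR\ge c$, then $\mb F^w\otimes R$ is a free resolution of $R/I_wR$. This applies in particular to $R=A$.
\end{thm}

\begin{proof}
\emph{Ranks.} Clearly $F_\phi=0$ unless $\phi\in\mc B(\tau)$. Let $\phi\in\mc B(\tau)$. We use Lemma~\ref{lem:B} and the identity $q(\psi+\tau)+q(\psi-\tau)=2q(\psi)+2$. If $q(\phi)=0$, then $M_{\phi+\tau}=0$, so $D_0$ is injective on $M_\phi\cong\mb Z$. If $q(\phi-\tau)=0$, then $M_{\phi-2\tau}=0$, so $D_0$ maps $M_\phi$ onto $M_{\phi-\tau}\cong\mb Z$.

\emph{The complex.} Write $p=p^w$, so that $D_p=UD_0U^{-1}$ has square zero. It lowers the level by one and does not raise $m_z$. So we have the quotient complex
\[
\mb M=(M^{\ge0}\otimes A,\ PD_p).
\]
Conjugation by $U$ turns its differential into $d=U^{-1}PUD_0$. The map $\pi=(1-P)D_0\colon M^{\ge0}\to F$ is surjective, with kernel
\[
Z=M^{\ge k}+(M^{\ge0}\cap\ker D_0).
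\]
Both $D_0$ and $H_0$ preserve $Z$, and $d=D_0$ on $Z\otimes A$. So $Z\otimes A$ is a contractible subcomplex. If $x\in M_\phi$ with $0\le m_z(\phi)<k$, then $\pi x=D_0x$ and $\pi dx=\partial D_0x$. Thus the quotient complex is $\mb F^w$. As $F$ is free, $\pi U^{-1}\colon\mb M\to\mb F^w$ is a quasi-isomorphism after every base change.

Modulo the variables we have $U=1$, and $PF=0$, so $\partial=0$. Homogeneity is clear from the weights of $U$ and $D_0$.

\emph{The zeroth homology.} Let $p^0$ be the part of $p$ with weights in $\mc E_0$. The subcomplex $M^0\otimes A$ of $\mb M$ has differential $D_{p^0}$, so it is a Koszul complex on the generators of $I_w$. Consider the chain map
\begin{equation}\label{eq:comparison}
\pi U^{-1}\colon M^0\otimes A\to\mb F^w .
\end{equation}
Modulo the variables, it sends $[\eps_\Gamma]$ to a generator of $F_{\eps_\Gamma}$. We have $0\in\mc B(\tau)$, since $q(-\tau)=2-2k$. By Lemma~\ref{lem:B} and the graded Nakayama lemma, \eqref{eq:comparison} is bijective in degree $0$ and surjective in degree $1$. Hence the zeroth homology of $\mb F^w$ is $A/I_w$.

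\emph{Acyclicity.} Let $\mf p$ be a prime of $R$ not containing $I_wR$. Over $R_{\mf p}$ the vector $p^0$ is unimodular. So $p^0=gv$, where $g$ is a product of operators $u_j(r),u_j^-(r)$ with $j\ne z_1$. Such a $g$ preserves each $M^m\otimes R_{\mf p}$. Therefore $(M^m\otimes R_{\mf p},D_{p^0})$ is isomorphic to $(M^m\otimes R_{\mf p},D_v)$, which is exact.

These complexes, for $m=0,1,\dots$, are the successive quotients of an exhaustive increasing filtration of $\mb M\otimes R_{\mf p}$. So $\mb M\otimes R_{\mf p}$ and $\mb F^w\otimes R_{\mf p}$ are exact. The acyclicity criterion now applies. Finally, $\grade I_w\ge c$ because $p^w$ is regular.
\end{proof}

\subsection{Betti numbers}

\begin{cor}\label{cor:betti}
Let $(R,\mf m,\Bbbk)$ be local and $p\in C_\tau$. Suppose that $I=I(p)$ is proper of grade at least $c$, and put $\lambda=\lambda(\tau)$, $\mu=\mu(\tau)$, $k=|\mu|$. Then $I$ is perfect of grade $c$, and the following hold.
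\begin{enumerate}
\item The $i$th Betti number of $R/I$ is the number of pairs $(\lambda',\mu')$ of finitely supported integer sequences such that $m=|\mu'|$ satisfies $0\le m<k$, $|\lambda'|=(c-1)m+i$, and
\begin{align*}
\|\lambda'\|^2+\|\mu'\|^2&\le(c-2)m^2+2(i-1)m+i,\\
\|\lambda-\lambda'\|^2+\|\mu-\mu'\|^2&\le(c-2)(k-m)^2-2(i-2)(k-m)+i-1 .
\end{align*}
\item The product of the classes of the $p_\theta$, $\theta\in\Gamma\subset\mc E_0$, in $\Tor^R(R/I,\Bbbk)$ is nonzero if and only if $\sum_{\theta\in\Gamma}(k-\lambda_\theta)<k$.
\item The $p_\theta$ with $\lambda_\theta>0$ minimally generate $I$, and the other $p_\theta$ with $\theta\in\mc E_0$ lie in $\mf mI$. The type of $I$, that is, the last Betti number, is the number of nonzero entries of $\mu$.
\end{enumerate}
\end{cor}

\begin{proof}
The complex $\mb F^w\otimes R$ is a minimal resolution of length at most $c$. Part (1) is the definition of $\mc B(\tau)$, rewritten using \eqref{eq:coords}. The comparison map \eqref{eq:comparison} computes the products in (2), and
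\[
q(\eps_\Gamma-\tau)=2\Big(1-k+\sum_{\theta\in\Gamma}(k-\lambda_\theta)\Big).
\]
This proves (2), and with Lemma~\ref{lem:B} it proves the first statement of (3). For $\phi=\kappa+\tau-\zeta_j$ we have $m_z(\phi)=k-1$, $q(\phi-\tau)=0$ and $q(\phi)=q(\eta_j-\chi\tau)=2(1-\mu_j)$. So $\phi\in\mc B(\tau)$ exactly when $\mu_j>0$.
\end{proof}

\begin{example}
Take $c=4$, $\lambda=(2,2,2,1,1,1,1)$ and $\mu=(3)$. For $i=2$, the values $m=0,1,2$ contribute $3$, $6$ and $3$ pairs. The Betti numbers are $1,7,12,7,1$.
\end{example}

\section{Flags and linkage}\label{sec:link}

Throughout this section $(R,\mf m)$ is local. We first check that the two ideals of a point are linked, and that every link arises in this way. The second statement follows the method of \cite{GNW1,Ni}, in which the special linear groups of the two long chains act in turn.

\begin{prop}\label{prop:link}
If $p\in C_\tau$ and $\grade K(p)\ge c$, then $J(p)=K(p):I(p)$.
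\end{prop}

\begin{proof}
By \eqref{eq:basechange}, it suffices to show that $J_w=K_w:I_w$ and $I_w=K_w:J_w$; when $I_w=(1)$ this says $J_w=K_w$. By Theorem~\ref{thm:res} and symmetry, each of $I_w,J_w$ is perfect of grade $c$ or the unit ideal.

We induct on the length of the word. For $p=v$ all three ideals are $(1)$. Pass from a generic point $p$ to $p'=n_j(X)p$, and extend all ideals to the larger polynomial ring. If $j\ne y_1,z_1$, the three ideals do not change. By symmetry we may assume $j=y_1$, so $I(p')=I(p)=I$.

Modulo $\mf b=(p_{\eps_1},\dots,p_{\eps_{c-1}})$, both $p_{\eps_c}$ and $p'_{\eps_c}$ are nonzerodivisors in $I$. By \eqref{eq:quadric} and \eqref{eq:onestep},
\[
p_{\eps_c}J(p')\equiv p'_{\eps_c}J(p)=p'_{\eps_c}\big(K(p):I\big)\equiv p_{\eps_c}\big(K(p'):I\big)\pmod{\mf b}.
\]
Cancelling gives $J(p')=K(p'):I$. Then $I=K(p'):J(p')$, by Theorem~\ref{thm:PSG} if $I$ is proper and trivially otherwise.
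\end{proof}

\begin{lem}\label{lem:normal}
Let $p\in C_\tau$. Let $a$ be a family such that $a_{\eps_1},\dots,a_{\eps_c}$ is a regular sequence, $I(a)=I(p)$, and $J(a)=K(a):I(p)$. Then $a$ has the flag of a point of $C_{\tau'}$ for some $\tau'\in W_{z_1}\tau$.
\end{lem}

\begin{proof}
Two finitely supported sequences $\mathbf b,\mathbf b'$ that generate the same ideal differ by elementary operations:
\begin{equation}\label{eq:whitehead}
(\mathbf b,0)\to(\mathbf b,\mathbf b')\to(0,\mathbf b')\to(\mathbf b',\mathbf b')\to(\mathbf b',0).
\end{equation}
So there is an element $g$ of some $L_\Theta$, with $z_1\notin\Theta$, such that $gp$ and $a$ have the same $\mc E_0$-coordinates. By Lemma~\ref{lem:cells}(3), $gp$ has the flag of a point in a cell. Proposition~\ref{prop:link} then gives $J(gp)=J(a)$.

Now apply \eqref{eq:whitehead} to the $\zeta$-coordinates in $R/K(a)$. This gives $g'$, supported on the nodes $z_2,z_3,\dots$, such that $g'gp$ has the flag of $a$. Apply Lemma~\ref{lem:cells}(3) to $g'g$.
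\end{proof}

Next we show that a regular flag determines its cell. Let $a$ be a regular family and $\alpha_j=\theta-\theta'$. Put $R'=R[X]_{(\mf m,X)}$ and $\mf b=(a_{\theta''}:\theta''>\theta)$. A \emph{$j$-mutation} of $a$ is a family $a'$ over $R'$ with
\[
a'_\theta=Xa_\theta-a_{\theta'},\qquad a'_{\theta'}=a_\theta,
\]
and with the other entries unchanged, except as follows. If $j=y_1$, we require for every $m$ that
\[
a_\theta\,a'_{\zeta_m}\equiv(\text{unit})\cdot a'_\theta\,a_{\zeta_m}\pmod{\mf b}.
\]
If $j=z_1$, we require the same of the $\eta$-entries. Mutations are regular by Lemma~\ref{lem:reg}. If $p$ is a regular point, then $n_j(X)p$ is a $j$-mutation of $p$ by Lemma~\ref{lem:step}.

\begin{lem}\label{lem:mutate}
Suppose that a regular family $a$ has the flag of $p\in C_\tau(R)$, and that $(\tau,\alpha_j)<0$. Then $j$-mutations of $a$ exist, and each has the flag of a point of $C_{s_j\tau}(R')$.
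\end{lem}

\begin{proof}
In a local ring, two generators of a cyclic module differ by a unit. So modulo $\mf b$ we have $a_\theta\equiv r_1p_\theta$ and $a_{\theta'}\equiv r_2p_{\theta'}+r_3p_\theta$, with $r_1,r_2$ units. Put $p'=n_j\big((r_1X-r_3)/r_2\big)p$. Then $a'_\theta\equiv r_2p'_\theta$, so $\mf a_\theta(a')=\mf a_\theta(p')$. By Lemma~\ref{lem:cells}(2), $p'$ has the flag of a point of $C_{s_j\tau}(R')$.

It remains to compare the other ideals in the flags of $a'$ and $p'$. They are extended from the common flag of $a$ and $p$, except for the $\mf a_{\zeta_m}$ when $j=y_1$ and the $\mf a_{\eta_m}$ when $j=z_1$. Say $j=y_1$. By \eqref{eq:quadric},
\[
a_\theta\,\mf a_{\zeta_m}(p')\equiv a'_\theta\,\mf a_{\zeta_m}(a)\pmod{\mf b}.
\]
So the congruences defining a mutation can be solved. For any solution, the right side is congruent to $a_\theta\,\mf a_{\zeta_m}(a')$. Since $a_\theta$ is a nonzerodivisor modulo $\mf b$, we get $\mf a_{\zeta_m}(a')=\mf a_{\zeta_m}(p')$.
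\end{proof}

\begin{prop}\label{prop:unique}
If regular points $p\in C_\tau$ and $p'\in C_{\tau'}$ have the same flag, then $\tau=\tau'$.
\end{prop}

\begin{proof}
We induct on $\ell(\tau)$, for all local rings at once. The coordinate $p_{\eps_1}$ is a unit exactly when $\tau=\eps_1$, which settles that case. Otherwise choose $j$ with $(\tau,\alpha_j)<0$, and consider the mutation $n_j(X)p'$ of $p'$. By Lemma~\ref{lem:mutate}, it has the flag of a point of $C_{s_j\tau}(R')$. By Lemma~\ref{lem:cells}(2), it also has the flag of a point of $C_{s_j\tau'}(R')$. This flag is regular, so $s_j\tau=s_j\tau'$ by induction.
\end{proof}

\section{Classification of grade $c$ licci ideals}\label{sec:class}

\subsection{The structure theorem}

\begin{lem}\label{lem:descent}
Let $(R,\mf m)\to S$ be a local homomorphism and let $I\subset R$ be perfect of grade $c$. If $\grade IS\ge c$ and $IS=I(p)$ for some $p\in C_\tau(S)$, then $I$ is licci.
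\end{lem}

\begin{proof}
We induct on $\ell(\tau)$. If $(\tau,\alpha_j)<0$ for some $j\ne z_1$, then $p=n_j(r)p_1$ with $p_1\in C_{s_j\tau}$ and $I(p_1)=I(p)$, and we are done by induction. So assume that $(\tau,\alpha_j)\ge0$ for all $j\ne z_1$. Since $IS$ is proper, $\tau\ne\eps_1$, and hence $(\tau,\alpha_{z_1})<0$.

By \eqref{eq:whitehead}, there are generators $b_1,\dots,b_n$ of $I$, some possibly zero, and $g\in\SL_n(S)$ such that the $\mc E_0$-coordinates of $gp$ are $b_1,\dots,b_n,0,\dots$. After a signed permutation of the $b_i$, all leading principal minors of $g$ are units.

For $i=1,\dots,c$ in turn, we add to $b_i$ an element of $\mf m\cdot(b_l:l\ne i)$ so that $b_1,\dots,b_i$ becomes a regular sequence in both $R$ and $S$. To see that this is possible, consider the associated primes of $R/(b_1,\dots,b_{i-1})$ and the contractions of those of $S/(b_1,\dots,b_{i-1})S$. None contains $I$, so none contains $(b_i)+\mf m\cdot(b_l:l\ne i)$. Now use prime avoidance for cosets \cite[Theorem 124]{Kap}. These changes do not alter $g$ modulo the maximal ideal of $S$.

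Thus $g=g'g''$, with $g'$ lower triangular and $g''$ upper unitriangular. By Lemma~\ref{lem:cells}(1), $p_2=g''p$ lies in $C_\tau$, and it has the flag of $gp$. Let $J=(b_1,\dots,b_c):I$. If $J=(1)$, then $I$ is a complete intersection. Otherwise $J$ is perfect and linked to $I$, and $JS=J(p_2)$ by \eqref{eq:basechange} and Proposition~\ref{prop:link}. Write $p_2=n_{z_1}(r)p_1$ with $p_1\in C_{s_{z_1}\tau}$. Then $JS=J(p_1)=I(\chi p_1)$, and $\ell(\chi s_{z_1}\tau)<\ell(\tau)$. So $J$ is licci by induction.
\end{proof}

\begin{thm}\label{thm:main}
Let $I$ be a proper ideal of grade $c\ge2$ in a Noetherian local ring $(R,\mf m)$. Then $I$ is licci if and only if there exist $\sigma\in{}^{z_1}W^{x_1}$ and a homomorphism $A_\sigma\to R$, sending the variables into $\mf m$, such that $I_\sigma R=I$. In that case $\sigma$ is unique, and $\mb F^\sigma\otimes R$ is the minimal free resolution of $R/I$.
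\end{thm}

\begin{proof}
If $\sigma$ exists, then $I$ is perfect by Corollary~\ref{cor:betti}. It is licci by Lemma~\ref{lem:descent}, applied to the identity of $R$. The resolution is given by Theorem~\ref{thm:res}.

Conversely, consider the ideals of the form $I(p)$ with $p$ in some $C_\tau$. The unit ideal is $I(v)$. If $K\subseteq I(p)$ is generated by a regular sequence of length $c$, then Lemma~\ref{lem:normal} gives a point $p'$ in a cell with
\[
K:I(p)=J(p')=I(\chi p').
\]
So every complete intersection $K=K:(1)$ has this form, and hence so does every licci ideal. As at the start of the proof of Lemma~\ref{lem:descent}, we may arrange that $(\tau,\alpha_j)\ge0$ for all $j\ne z_1$. Then $\tau=\sigma\eps_1$ with $\sigma\in{}^{z_1}W^{x_1}$.

For uniqueness, suppose $I=I(p)=I(p')$ with $p\in C_\tau$ and $p'\in C_{\tau'}$. Choose one family $a$ for $I$ as in Lemma~\ref{lem:normal}. Its flag is regular. It is the flag of a point in a cell indexed by $W_{z_1}\tau$, and also of a point in a cell indexed by $W_{z_1}\tau'$. By Proposition~\ref{prop:unique}, the two orbits coincide.
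\end{proof}

We write $\Psi(I)$ for this $\sigma$, or equivalently for its double coset, for the orbit $W_{z_1}\sigma\eps_1$, or for the pair $(\lambda,\mu)$. The \emph{deviation} of $I$ is its minimal number of generators minus $c$. The diagram $T_{c-1,d+1,t+1}$ is the part of $T$ whose arms end at $y_d$ and $z_t$.

\begin{thm}\label{thm:classes}
For ideals of grade $c$ the following hold.
\begin{enumerate}
\item If $J$ is a specialization of a perfect ideal $I$, then $I$ is licci if and only if $J$ is. In that case $\Psi(I)=\Psi(J)$.
\item For every field $\Bbbk$, each $\sigma\ne e$ equals $\Psi(I)$ for a licci ideal in a power series ring over $\Bbbk$. A licci ideal has deviation at most $d$ and type at most $t$ if and only if $\Psi(I)$ lies in the Weyl group of $T_{c-1,d+1,t+1}$.
\item Licci ideals $J_1,J_2$ in local rings of the same residue characteristic satisfy $J_1\approx J_2$ if and only if $\Psi(J_1)=\Psi(J_2)$. In power series rings over one field, this holds if and only if they have a common deformation, that is, the same Herzog class.
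\item Two classes contain directly linked ideals if and only if they are $W_{z_1}\tau$ and $W_{z_1}\chi\tau$ for some $\tau\in W\eps_1$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) A local homomorphism carries $C_\tau$ into $C_\tau$, so Theorem~\ref{thm:main} gives one direction and the equality. Lemma~\ref{lem:descent} gives the other direction.

(2) The ideal $I_\sigma\Bbbk[[X_1,\dots,X_\ell]]$ is proper and has grade at least $c$, since $p^\sigma$ is regular over $\Bbbk[X_1,\dots,X_\ell]$. So it is licci of class $\sigma$. By Corollary~\ref{cor:betti}(3), the bounds on deviation and type say that $\lambda$ has at most $c+d$ parts and $\mu$ has at most $t$ parts. Equivalently, $\eps_1-\sigma\eps_1$ is supported on $T_{c-1,d+1,t+1}$. Its support is the set of letters in a reduced word for $\sigma$, because each letter subtracts a positive multiple of its simple root.

(3) If $J_1\approx J_2$, apply (1). If both have class $\sigma$, localize $A_\sigma$ at the prime generated by the variables and the residue characteristic. The resulting ideal specializes to both.

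For power series rings we argue as in \cite{GNW1}. A deformation of $J_i$ is perfect and specializes to $J_i$, so a common deformation forces $\Psi(J_1)=\Psi(J_2)$. Conversely, let $\varphi_i\colon A_\sigma\to S_i=\Bbbk[[Z^{(i)}]]$ give $J_i$, and extend $I_\sigma$ to $\Bbbk[[X,Z^{(1)},Z^{(2)}]]$. Factoring out $Z^{(2)}$ and all $X_m-\varphi_1(X_m)$ gives $(S_1,J_1)$. This sequence is regular modulo $I_\sigma$, because that quotient is Cohen--Macaulay and the codimension is preserved. The same holds for $J_2$.

(4) Necessity follows from Lemma~\ref{lem:normal}. Conversely, if $\tau=w\eps_1$ and both classes are nontrivial, then $I_w$ and $J_w$ extend to linked ideals of $\Bbbk[[X_1,\dots,X_\ell]]$ by Proposition~\ref{prop:link} and Theorem~\ref{thm:PSG}.
\end{proof}

In terms of partitions, (4) is the following rule, proved for $c=3$ in \cite{GNW2}. Choose $c$ entries of $\lambda$, with zeros allowed. The remaining entries form the new partition $\tilde\mu$. The new partition $\tilde\lambda$ consists of the parts of $\mu$ together with the chosen entries, each increased by $|\tilde\mu|-|\mu|$.

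\subsection{Homogeneous licci ideals}
Let $I$ be a homogeneous ideal of grade $c$ in a standard graded polynomial ring over a field. Assume that $I$ is licci after localization at the irrelevant ideal $\mf m$, with class $(\lambda,\mu)$. Let $d_1,\dots,d_n$ be the degrees of its minimal generators, and let $d'_1,\dots,d'_t$ be the degrees of the generators of the last module in its minimal resolution.

\begin{prop}\label{prop:graded}
The degrees can be ordered so that $\sum_i\lambda_id_i=\sum_j\mu_jd'_j$.
\end{prop}

\begin{proof}
We first prove a claim. Let $S$ be a polynomial ring over a field, graded by giving the variables arbitrary integer degrees, and let $\mf n$ be the ideal of the variables. Let $\gamma\colon\Lambda\to\mb Z$ be linear, and let $a$ be a family with $a_\theta\in S_{\gamma(\theta)}$. \emph{If $a$ is regular over $S_{\mf n}$ and has the flag of a point of $C_\tau(S_{\mf n})$, then $\gamma(\tau)=0$.}

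If $\tau=\eps_1$, then $a_{\eps_1}\notin\mf n$, so its degree is $0$. Otherwise choose $j$ with $(\tau,\alpha_j)<0$, write $\alpha_j=\theta-\theta'$, and give $X$ the degree $\gamma(\theta')-\gamma(\theta)$. We show that there is a $j$-mutation in $S[X]$ that is homogeneous for $\gamma\circ s_j$. This is clear unless $j=y_1$ or $z_1$; say $j=y_1$.

By Lemma~\ref{lem:mutate}, $r\,a'_\theta a_{\zeta_m}\in\mf b+(a_\theta)$ for some $r\notin(\mf n,X)$. We may replace $r$ by its component of degree zero. So we can take $a'_{\zeta_m}$ homogeneous of degree $\gamma(\zeta_m+\eta_1-\eps_c)=\gamma(s_j\zeta_m)$, and zero if $a_{\zeta_m}=0$. By Lemma~\ref{lem:mutate} and induction on $\ell(\tau)$, the map $\gamma\circ s_j$ vanishes on $s_j\tau$. This proves the claim.

Now let $a_{\eps_1},\dots,a_{\eps_c}$ be a homogeneous regular sequence in $\mf mI$, generating an ideal $K$. Let $a_{\eta_1},\dots,a_{\eta_n}$ be minimal generators of $I$. Let $a_{\zeta_1},\dots,a_{\zeta_t}$ minimally generate $(K:I)/K$; by Theorem~\ref{thm:PSG}, their degrees are $\sum_i\deg a_{\eps_i}-d'_j$. Set all other entries equal to zero. By Lemma~\ref{lem:normal}, the claim applies with some $\tau$ in the class of $I$.

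The degrees assigned to the zero entries are arbitrary, so $\tau$ involves only the $\eps_i$, $\eta_1,\dots,\eta_n$ and $\zeta_1,\dots,\zeta_t$. Since $K\subseteq\mf mI$, Corollary~\ref{cor:betti}(3) gives $\lambda_{\eps_i}(\tau)=0$. Thus
\[
\tau=\sum_{i\le n}\lambda_{\eta_i}(\tau)\,\eta_i-\sum_{j\le t}\mu_j(\tau)\,(\kappa-\zeta_j),
\]
and $\gamma(\tau)=0$ is the desired equation.
\end{proof}

\begin{cor}\label{cor:huneke}
Suppose that all $d_i$ equal $\delta$ and all $d'_j$ equal $\delta'$, as happens when $I$ is Gorenstein and generated in one degree. Then $n\le(c-1)\delta+1\le\delta'$.
\end{cor}

\begin{proof}
With $k=|\mu|$, Proposition~\ref{prop:graded} reads $((c-1)k+1)\delta=k\delta'$. So $k$ divides $\delta$, and $\delta'=(c-1)\delta+\delta/k$. By Corollary~\ref{cor:betti}(3), $n\le|\lambda|=(c-1)k+1\le(c-1)\delta+1$.
\end{proof}

According to \cite{HPU}, Huneke asked in 1984 whether the first inequality holds for all equigenerated Gorenstein licci ideals. It is proved in \cite{HPU} under additional hypotheses, for instance for monomial ideals in that class.

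\section{Conclusion}\label{sec:concl}

The main results can be summarized as follows.

\begin{thm*}
For each $c\ge2$ there are ideals $I_\sigma$ in polynomial rings over $\mb Z$, indexed by the nontrivial double cosets in $W_{z_1}\backslash W/W_{x_1}$. The licci ideals of grade $c$ in Noetherian local rings are exactly the specializations of their localizations at primes containing the variables. Each licci ideal arises from only one $\sigma$, and its minimal free resolution is the corresponding specialization of \eqref{eq:F}.
\end{thm*}

For $c=3$ in equicharacteristic zero, this is the classification of \cite{GNW1}; the proof here does not use that result. The last section of \cite{GNW1} lists what was missing for larger $c$: existence outside the Dynkin range, uniqueness of $\sigma$, the Betti numbers, and a uniform description of the differentials. These are supplied by Theorem~\ref{thm:main}, Corollary~\ref{cor:betti} and Theorem~\ref{thm:res}. For Gorenstein rings with infinite residue field, results on the behaviour of the licci property under deformation and specialization, of the kind in Theorem~\ref{thm:classes}(1), go back to \cite{HU88,Ulr}.

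Two problems are not settled here. The higher structure maps of \cite{GNW1} exist for all perfect ideals of grade three, and they give information about non-licci ideals as well. Our construction produces a point only for licci ideals. Also, Huneke, Polini and Ulrich conjecture that $n\le\max_jd'_j$ for every homogeneous licci ideal \cite[Conjecture 1.2]{HPU}. Corollary~\ref{cor:huneke} proves this only when the generators have one degree and the last syzygies have one degree.

\end{document}
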